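\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newtheorem{example}{Example}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\hL}{\widehat L}
\newcommand{\hA}{\widehat A}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\operatorname{gap}}

\title[Ma\~n\'e's conjecture in the $C^2$ topology]{Ma\~n\'e's conjecture in the $C^2$ topology and zero-temperature measures for continuous alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Ma\~n\'e's conjecture in the $C^2$ topology in every dimension: for any Tonelli Lagrangian on a closed manifold, an open and dense set of $C^2$ potentials makes the Ma\~n\'e set a single hyperbolic periodic orbit or fixed point. The proof perturbs twice, first to create closed curves whose action is exponentially small in their period, and then to turn such a curve into the only minimizer. We also show that finite range potentials whose alphabet is a closed manifold have a periodic zero-temperature measure on a $C^2$ open and dense set.
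\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Optimal behavior is expected to be typically periodic, both in dynamics and in statistical mechanics. Let $S$ be a compact space and let $\phi$ be a continuous function on the shift space $S^{\bZ}$ that depends on $k$ consecutive coordinates. An invariant probability measure is \emph{maximizing} if it gives $\phi$ the largest integral. As $t\to\infty$, the equilibrium states $\mu_{t\phi}$ accumulate on maximizing measures. If they converge, the limit $\mu_{\infty,\phi}$ is the \emph{zero-temperature measure}.

\begin{question}[Finite alphabets]
If $S$ is finite, is $\mu_{\infty,\phi}$ typically supported on a periodic orbit?
\end{question}
\begin{question}[Continuous alphabets]
Does the same hold when $S$ is a closed manifold and $\phi$ is differentiable?
\end{question}
\begin{question}[Ma\~n\'e's conjecture]
Let $L$ be a Tonelli Lagrangian on a closed manifold $M$. For a generic potential $V\colon M\to\bR$, is the minimizing measure of $L+V$ supported on a periodic orbit or a fixed point?
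\end{question}

The third question, raised by Ma\~n\'e \cite{Ma}, is the continuous time version of the second. It is one of the origins of ergodic optimization.

Question 1 is well understood. Br\'emont \cite{Br} proved that $\mu_{\infty,\phi}$ exists, and Nekhoroshev \cite{N} that it is generically periodic. Wolf and Yang \cite{WY} classified the potentials by finitely many convex cones, the open ones corresponding to periodic orbits. Their argument uses that the relevant rotation sets are polyhedra. This fails for continuous alphabets, where optimal orbits can fill a quasi-periodic torus or a Cantor set.

For Lipschitz potentials over hyperbolic maps, generic periodicity was conjectured by Yuan and Hunt \cite{YH}. It was proved by Contreras \cite{C1} for expanding maps, and in general by Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ}. See \cite{GSZ,HKL,HJXZ} for recent developments. In Questions 2 and 3 the dynamics of the optimal orbits depends on the potential, and it need not be hyperbolic.

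Ma\~n\'e \cite{Ma} showed that the minimizing measure is generically unique. Figalli and Rifford closed the Aubry set by $C^1$ small potentials \cite{FR2}, and by $C^2$ small potentials when a sufficiently regular critical subsolution exists \cite{FR1}. Contreras, Figalli and Rifford \cite{CFR} proved that Aubry sets on surfaces are $C^2$ generically hyperbolic. Contreras \cite{C2} then closed hyperbolic Aubry sets, and so obtained the $C^2$ conjecture on surfaces. To our knowledge the $C^2$ case was open in every dimension greater than two.

\subsection{Statement of the Results}
The Ma\~n\'e set, defined in Section 2.1, contains the Aubry set and the support of every minimizing measure. A periodic orbit is called hyperbolic if it is hyperbolic within its energy level. Our main result is the following.

\begin{thmA}
Let $L$ be a $C^2$ Tonelli Lagrangian on a closed connected manifold $M$. Let $\cU$ be the set of $V\in C^2(M)$ for which the Ma\~n\'e set of $L+V$ is a single hyperbolic periodic orbit or a single hyperbolic fixed point. Then $\cU$ is open and dense in $C^2(M)$.
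\end{thmA}

For $V\in\cU$ this orbit is the Aubry set and carries the unique minimizing measure. Since $\cU$ is open, the perturbation can be chosen smooth. Its smallness is only in the $C^2$ norm: we do not settle the conjecture in the $C^r$ topology for $r>2$.

In Lagrangian dynamics, cohomology classes play the role of the direction vectors of rotation sets in \cite{WY}.

\begin{corollary}\label{cor}
For every $V$ in a residual subset of $C^2(M)$ there is an open and dense set of classes $[\omega]\in H^1(M,\bR)$ for which the Ma\~n\'e set of $L-\omega+V$ is a single hyperbolic periodic orbit or fixed point.
\end{corollary}

The same method answers Question 2 in the $C^2$ topology, with no twist or convexity assumption. Here equilibrium states are taken relative to the volume on $S$, as in \cite{LMMS}.

\begin{thmB}
Let $S$ be a closed smooth manifold, not necessarily connected, and let $k\ge2$. Every $\phi$ in an open and dense subset of $C^2(S^k)$ has a unique maximizing measure, and it is supported on a periodic orbit. In particular $\mu_{\infty,\phi}$ exists and is periodic.
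\end{thmB}

For finite $S$ this is the generic periodicity statement of \cite{N,WY} for the full shift.

We describe the idea. Consider a closed curve of period $T$ and action $A$, whose strands are at distance at least $g$ from each other. A $C^2$ small potential can dig a channel of width $g$ along it. If $A\ll g^2$, the channel traps the minimizers. This use of channels, and the period halving that produces such curves from very good periodic approximations, are adapted from \cite{YH,C1,HLMXZ,C2}. In those works the approximations come from hyperbolicity, through \cite{BQ}.

In general one only has $A=O(g^2)$, and the channel does not trap. The new observation is that it still forces the minimizers to follow the curve for times proportional to $T$. Inside the channel the action is uniformly convex, so two passages along the same stretch come exponentially close. (The link between convexity and hyperbolicity goes back to \cite{AMB,CI1}.) Thus a first channel creates closed curves of action $e^{-cT}$, and a second channel finishes the proof.

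Section 2 collects background and some estimates for closed curves. In Section 3 we study minimizers in a channel. Theorem A and Corollary \ref{cor} are proved in Section 4, and Theorem B in Section 5. Appendix A contains two examples.

\section{Preliminaries}
\subsection{Tonelli Lagrangians}
We embed $M$ in $\bR^D$, write $|\cdot|$ for the Euclidean norm, and let $\pi$ be the smooth nearest point retraction onto $M$. A $C^2$ function $L\colon TM\to\bR$ is \emph{Tonelli} if $\partial_v^2L>0$ and $L$ is superlinear in $v$. Solutions of the Euler--Lagrange equation are called \emph{extremals}.

The \emph{critical value} $c(L)$ is the least $c$ such that $\int(L+c)\ge0$ along every closed curve. The \emph{action} of a curve is $\int(L+c(L))$. A curve $x\colon\bR\to M$ is \emph{semi-static} if each of its segments has least action among all curves, of any duration, with the same endpoints. The \emph{Ma\~n\'e set} consists of the points $(x(0),\dot x(0))$ with $x$ semi-static.

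We use the following standard facts \cite{CI2,Fa}.
\begin{enumerate}
\item[(a)] Extremals are $C^2$, and the Legendre transform conjugates their flow to the $C^1$ flow of a $C^2$ Hamiltonian $H$. The energy $\partial_vL\cdot v-L$ is conserved, and its sublevel sets are compact.
\item[(b)] Semi-static curves are extremals of energy $c(L)$. The Ma\~n\'e set is nonempty, compact and invariant.
\item[(c)] The least action $a_L(T)$ of a $T$-periodic curve is attained by a periodic extremal and is continuous in $T>0$.
\end{enumerate}
Since $|c(L+V)-c(L)|\le\|V\|_\infty$, the number $a_{L+V}(T)$ is continuous in $V$. We also use a theorem of Bernard \cite{Be}: there is $u\in C^{1,1}(M)$ with $H(x,du_x)\le c(L)$ for all $x$.

\subsection{Estimates for closed curves}
Adding a constant to $L$, we assume $c(L)=0$, and we write $a=a_L$. Until the end of Section 3 we also assume that $L(x,0)>0$ for all $x$. Constants $c,C>0$ depend only on $L$ and may change from line to line. Put
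\[
\hL(x,v)=L(x,v)-du_x(v)\ge0,\qquad \hA(x)=\int\hL(x,\dot x)\,dt .
\]
Then $\hA$ differs from the action by a boundary term. The function $\hL(x,\cdot)$ is minimal at $X(x)=\partial_pH(x,du_x)$, and $X$ is a Lipschitz vector field.

Fix $R\ge1$ bounding the speed and the acceleration in $\bR^D$ of two kinds of curves:
\begin{itemize}
\item extremals of $L+V$ with $\|V\|_{C^1}\le1$ and energy in $[-1,1]$;
\item periodic extremals of $L$ with mean action at most $1$.
\end{itemize}
By convexity,
\begin{equation}\label{lower}
\hL(x,v)\ge c\,|v-X(x)|^2\qquad\text{for }|v|\le R .
\end{equation}
Choose $v_0,b\in(0,1)$ such that $\hL\ge b$ whenever $|v|\le2v_0$, and put $\tau=v_0^2/(8R^2)$. Along the curves above, $\dot x-X(x)$ is uniformly Lipschitz in time. Hence \eqref{lower} gives
\begin{equation}\label{velocity}
\sup_I|\dot x-X(x)|\le C\,\hA(x|_I)^{1/3}\qquad\text{if }|I|\ge\tau .
\end{equation}

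\begin{lemma}\label{connect}
Let $x\colon[0,\tau]\to M$ have speed at most $R$, let $p\in M$ and put $\rho=|p-x(\tau)|$. There is a curve $y\colon[0,\tau]\to M$ from $x(0)$ to $p$ with
\[
|y-x|\le C\rho\qquad\text{and}\qquad \hA(y)\le\tfrac32\hA(x)+C\rho^2 .
\]
The same holds with the two endpoints exchanged.
\end{lemma}
\begin{proof}
If $\rho$ is bounded below, any curve of bounded speed will do. For small $\rho$ put $y_\theta(t)=\pi\big(x(t)+\theta\frac t\tau(p-x(\tau))\big)$ and $F(\theta)=\hA(y_\theta)$, for $-2\le\theta\le1$. As $L\in C^2$ and $u\in C^{1,1}$, the derivative $F'$ is $C\rho^2$-Lipschitz. From $F(-2)\ge0$ we get $F'(0)\le\frac12F(0)+C\rho^2$. Take $y=y_1$.
\end{proof}

\begin{lemma}\label{closing}
Let $\|V\|_\infty\le1$, let $x$ be semi-static for $L+V$, let $s<t$, and put $\rho=|x(s)-x(t)|$. Then $a_{L+V}(T')\le C\rho$ for some $T'\in[t-s,\,t-s+C\rho]$.
\end{lemma}
\begin{proof}
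A unit speed minimal geodesic between $x(s)$ and $x(t)$ has action at most $C\rho$ in either direction. Therefore so does $x|_{[s,t]}$. Close this segment with the geodesic.
\end{proof}

\subsection{Loops and channels}
A \emph{loop} is a periodic extremal $\gamma$ of $L$ with period $T\ge\tau$ and action $A<b\tau$. Its speed is at least $v_0$, since otherwise it would be at most $2v_0$ on an interval of length $\tau$. It follows that $T>2\tau$. We define
\[
\gap(\gamma)=\min\{|\gamma(s)-\gamma(t)|:\ \tau\le t-s\le T-\tau\}.
\]

\begin{lemma}\label{gap}
There is $C_1\ge1$ with the following property. Let $j\ge0$, let $T$ minimize $T^ja(T)$ on $[\tau,T_0]$, and let $\gamma$ be a loop of period $T$ and action $A=a(T)$. Then
\[
A\le C_1\gap(\gamma)^2\quad(j=0),\qquad (2^j-\tfrac32)A\le C_1\gap(\gamma)^2\quad(j\ge1).
\]
\end{lemma}
\begin{proof}
Cut $\gamma$ at two times realizing the gap, and close both arcs by Lemma \ref{connect}. The two closed curves have periods in $[\tau,T_0]$.

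For $j=0$, one of them has action at most $\frac34A+C\gap(\gamma)^2$. By minimality this is at least $A$.

For $j\ge1$, the shorter one has action at most $\frac32A+C\gap(\gamma)^2$. Its period is at most $T/2$, so by minimality its action is at least $2^jA$.
\end{proof}

Let $\gamma$ be a loop and let $0<g\le\gap(\gamma)$ be small. Write $d(p)$ for the distance from $p\in\bR^D$ to $\gamma$. Suppose $d(p)<g/3$. The parameters of any two nearest points on $\gamma$ then differ by less than $\tau$. Within time $\tau$ of a nearest point, $t\mapsto|p-\gamma(t)|^2$ is strictly convex, by the choice of $\tau$. So the nearest point $\gamma(\sigma(p))$ is unique.

By the implicit function theorem the \emph{phase} $\sigma(p)\in\bR/T\bZ$ is $C^1$. Since $\nabla d^2=2(p-\gamma(\sigma))$, the function $d^2$ is $C^2$, and
\begin{equation}\label{tube}
D\sigma=\frac{\langle\dot\gamma(\sigma),\cdot\,\rangle}{|\dot\gamma(\sigma)|^2}+O(g),\qquad D^2(d^2)=2\Pi_\sigma+O(g).
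\end{equation}
Here $\Pi_t$ is the orthogonal projection onto $\dot\gamma(t)^\perp$.

Fix a smooth nondecreasing function $\psi$ on $[0,\infty)$ with $\psi(s)\le s$, equal to $s$ for $s\le1/64$ and constant for $s\ge1/16$. For $\eps\in(0,1]$ the \emph{channel potential} is
\begin{equation}\label{channel}
V=\eps g^2\,\psi(d^2/g^2).
\end{equation}
It satisfies $0\le V\le\eps d^2$, $\|V\|_{C^1}\le Cg$ and $\|V\|_{C^2}\le C\eps$.

\section{Minimizers in a channel}
Fix $K\ge1$ and $\eps\in(0,1]$. In this section $\gamma$ is a loop of period $T$ and action $A$, the number $g$ is small, and
\[
g\le\gap(\gamma),\qquad A\le Kg^2 .
\]
The potential $V$ is given by \eqref{channel}, and $m=-c(L+V)$. As $V\ge0$ and $V$ vanishes on $\gamma$, we have $0\le m\le A/T$. Constants $c_*,C_*>0$ may depend on $K$ and $\eps$, but not on $\gamma$ or $g$.

We first bound the cost that a minimizer can afford, and the cost of leaving the channel.

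\begin{lemma}\label{confine}
Let $x$ be semi-static for $L+V$, and write $d_t=d(x(t))$.
\begin{enumerate}
\item[(a)] For all $s<t$,
\[
\int_s^t(\hL+V)\le m(t-s)+4A+C(d_s^2+d_t^2).
\]
\item[(b)] If $d_t$ takes both values $g/20$ and $g/10$ on an interval $I$, then $\int_I(\hL+V)\ge c_1g^2$, where $c_1=c_1(L,K,\eps)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Compare $x|_{[s,t]}$ with the curve that goes from $x(s)$ to $\gamma$ in time $\tau$, follows $\gamma$ for less than one period, and reaches $x(t)$ in time $\tau$. The two connecting pieces are given by Lemma \ref{connect}, applied to arcs of $\gamma$ that start or end at the nearest points. Along this curve the integral of $\hL+V$ is at most $4A+C(d_s^2+d_t^2)$. Now use that $x$ is semi-static and $m\ge0$.

(b) Reversing time if necessary, take $[t_1,t_1+h]\subset I$ on which $g/20\le d_t\le g/10$, with $d_{t_1}=g/20$ and $d_{t_1+h}=g/10$. Compare $x$ with the time shift of $\gamma$ that starts at the point nearest to $x(t_1)$. If $h\le\tau$, then \eqref{lower} and Gronwall's inequality give
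\[
\frac g{10}\le e^{Ch}\Big(\frac g{20}+C\sqrt h\,\big(\hA(x|_I)^{1/2}+\sqrt K\,g\big)\Big).
\]
So there is $h_0=h_0(L,K)>0$ such that $h\le h_0$ implies $\hA(x|_I)\ge g^2$. If $h>h_0$, then $\int_IV\ge h_0\eps g^2/400$.
\end{proof}

Next we show that the channel contracts. Given $\eta>0$, call an extremal segment $x$ of $L+V$ \emph{guided} if it has energy $-m$ and
\[
d(x)<g/10,\qquad |\dot x-\dot\gamma(\sigma(x))|<\eta .
\]
By \eqref{tube} its phase increases at the rate $1+O(\eta+g)$. We may therefore parametrize it by a lift $t\in\bR$ of its phase. Let $s(t)$ be the derivative of the original time with respect to $t$, and put $z_x=(x,\dot x,s)$ in this parametrization.

For two guided segments $x,y$ over a common range of phases we write
\[
\zeta=z_y-z_x=(w,\dot w,\varsigma),\qquad b_j=\int_j^{j+1}|\zeta|^2\,dt .
\]
Note that $w=y-x$ is orthogonal to $\dot\gamma$.

\begin{lemma}\label{contract}
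There are an integer $N$ and $\eta>0$, depending only on $L,K,\eps$, such that the following holds when $g\le\eta$. For any two guided segments over $[j-N,\,j+N+1]$,
\begin{equation}\label{half}
b_j\le\tfrac12\max_{|i-j|\le N}b_i .
\end{equation}
\end{lemma}
\begin{proof}
For $x$ near $M$, $v\in\bR^D$ and $s>0$ define
\begin{align*}
G(x,v,s)&=s\,L\big(\pi(x),d\pi_xv/s\big)+|v-d\pi_xv|^2,\\
P(x)&=V(\pi(x))+\eps|x-\pi(x)|^2-m .
\end{align*}
Then $\int(G+sP)\,dt$ is the action for $L+V$ of the curve $\pi\circ x$, run with the time $\int s\,dt$, plus squares that vanish for curves in $M$. Hence $z_x$ and $z_y$ are critical for this integral under compactly supported variations $(\xi,\dot\xi,\vartheta)$. Criticality in $\xi$ is the Euler--Lagrange equation, and criticality in $\vartheta$ says that the energy is $-m$. Subtracting the two conditions gives
\begin{equation}\label{weak}
\int B\big[\zeta,(\xi,\dot\xi,\vartheta)\big]\,dt=0,
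\end{equation}
where $B(t)$ is the average of the Hessian of $G+sP$ over the segment from $z_x(t)$ to $z_y(t)$.

This segment is within $O(\eta)$ of $z_0=(\gamma,\dot\gamma,1)$. On it $V\circ\pi=\eps d^2\circ\pi$, so \eqref{tube} gives $DP=O(g)$ and $D^2P=2\eps\Pi_t+O(g)$. Therefore, for $Z=(\xi,\nu,\vartheta)$,
\begin{equation}\label{hessian}
B[Z,Z]=D^2G(z_0)[Z,Z]+2\eps|\Pi_t\xi|^2+o(1)|Z|^2 ,
\end{equation}
where $o(1)\to0$ uniformly as $\eta\to0$.

Let $\chi$ be a Lipschitz function supported in $[j-N,j+N+1]$. From now on
\[
Z=(\xi,\dot\xi,\vartheta),\qquad \xi=\chi w,\qquad\vartheta=\chi\varsigma .
\]
Testing \eqref{weak} with the variation $(\chi^2w,(\chi^2w)^{\textstyle\cdot},\chi^2\varsigma)$ yields
\begin{equation}\label{identity}
\int B[Z,Z]=\int\dot\chi^2\,B[(0,w,0),(0,w,0)]\le C\int\dot\chi^2|w|^2 .
\end{equation}
We bound the left side from below in two ways.

\emph{Convexity in the velocity.} Let $\Pi_M$ be the orthogonal projection onto $T_\gamma M$. The part of $D^2G(z_0)[Z,Z]$ that involves only $(\dot\xi,\vartheta)$ is
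\[
\partial_v^2L\big[\Pi_M\dot\xi-\vartheta\dot\gamma\big]^2+2|\dot\xi-\Pi_M\dot\xi|^2\ \ge\ c\,|\dot\xi-\vartheta\dot\gamma|^2 .
\]
Since $\xi\perp\dot\gamma$, we have $\langle\dot\xi,\dot\gamma\rangle=-\langle\xi,\ddot\gamma\rangle$. Hence $B[Z,Z]\ge c|Z|^2-C|\xi|^2$, and \eqref{identity} gives
\begin{equation}\label{caccioppoli}
\int|Z|^2\le C\int(\chi^2+\dot\chi^2)|w|^2 .
\end{equation}

\emph{Almost minimality of $\gamma$.} For fixed $N$ we claim that
\begin{equation}\label{almost}
\int D^2G(z_0)[Z,Z]\ge-o(1)\int|Z|^2 .
\end{equation}
Indeed, $A\le K\eta^2\to0$. So any sequence of segments of loops, of duration $2N+1$ and with $\eta\to0$, has a $C^1$ limit point with $\hA=0$. Since $\hL\ge0$, this limit has least action among all curves of any duration with the same endpoints. The second variation of $\int G$ is thus nonnegative along it. The claim follows from the continuity of $D^2G$.

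Now combine \eqref{hessian}--\eqref{almost}, using $\Pi_t\xi=\xi$. For $\eta$ small in terms of $N$, $K$ and $\eps$ we obtain
\[
\eps\int\chi^2|w|^2\le C\int\dot\chi^2|w|^2 ,
\]
with $C$ independent of $N$. Let $\chi$ equal $1$ on $[j-1,j+2]$ and decrease linearly to $0$ at the two ends. Then
\[
\int_{j-1}^{j+2}|w|^2\le\frac C{\eps N}\max_{|i-j|\le N}b_i .
\]
By \eqref{caccioppoli}, with a cutoff supported in $[j-1,j+2]$, we also have $b_j\le C\int_{j-1}^{j+2}|w|^2$. It remains to choose $N$ large and then $\eta$ small.
\end{proof}

We fix this $\eta$, small enough that $b_j\le1$ always. By \eqref{velocity} and Lemma \ref{confine}(a) we have the following for small $g$. If a semi-static curve has $\hA\le C_*g^2$ on an interval of length at least $\tau$, then its subsegments there that lie in $\{d<g/10\}$ are guided.

The two propositions below are the two perturbations.

\begin{proposition}\label{first}
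Suppose that $a(T)>0$ for all $T>0$. For every $j\ge1$ there are arbitrarily $C^2$ small potentials $V$ such that $a_{L+V}(T')<(T')^{-j}$ for some $T'\ge j$.
\end{proposition}
\begin{proof}
Fix $\eps$. By compactness, a semi-static curve of $L$ has arbitrarily close pairs of points at times at least $\tau$ apart. So Lemma \ref{closing} gives $\inf_{T\ge\tau}a(T)=0$.

Let $T$ minimize $a$ on $[\tau,T_0]$, and let $\gamma$ realize $A=a(T)$. As $T_0\to\infty$ we have $A\to0$, and $T\to\infty$ because $a$ is positive and continuous. By Lemma \ref{gap} we may take $K=C_1$ and $g=\sqrt{A/K}$.

Let $x$ be semi-static for $L+V$. Call $t$ a \emph{return} if $d_t\le g/20$. At all other times
\[
V\ge\eps g^2/400\ge2m,
\]
provided $T$ is large, since $m\le Kg^2/T$. By Lemma \ref{confine}(a), returns occur at arbitrarily large positive and negative times, and an interval without returns has length at most $C_*$. Choose returns $s<t$ with $4T\le t-s\le5T$. The same inequality gives
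\[
\int_s^t(\hL+V)\le C_*g^2 .
\]
So the times in $[s,t]$ that are not returns have measure at most $C_*$. By Lemma \ref{confine}(b), the returns lie in at most $C_*$ components of $[s,t]\cap\{d_t<g/10\}$. On these components $x$ is guided, and its phase advances by at least $3T$ in total.

Cut $\bR/T\bZ$ into $q$ equal arcs. Each component passes through at most two arcs incompletely, so there are at least $3q-2C_*$ complete passages. Fix $q>C_*$, independently of $T$. Then some arc is traversed twice, during disjoint time intervals.

Iterating \eqref{half} from the middle of this arc shows that the two passages come within $C_*e^{-c_*T}$ of each other. This happens at two times whose difference lies between $T/(2q)$ and $5T$. Lemma \ref{closing} now gives $T'\in[T/(2q),6T]$ with
\[
a_{L+V}(T')\le C_*e^{-c_*T}.
\]
Let $T_0$ be large, and recall that $\|V\|_{C^2}\le C\eps$.
\end{proof}

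\begin{proposition}\label{second}
For every $\eps\in(0,1]$ there is $\kappa>0$ with the following property. If $\gamma$ is a loop, $g\le\gap(\gamma)$ is small and $A\le\kappa g^2$, then the Ma\~n\'e set of $L+V$ is a single hyperbolic periodic orbit.
\end{proposition}
\begin{proof}
Take $K=1$. With the constants of Lemma \ref{confine}, choose $\delta\in(0,1/20)$ and $\kappa\le1$ such that
\[
4\kappa+2C\delta^2<c_1/2,\qquad \kappa/\tau\le\eps\delta^2/2 .
\]
Then $V\ge2m$ wherever $d\ge\delta g$. Let $x$ be semi-static for $L+V$. As before, every component $(s,t)$ of $\{d_t>\delta g\}$ is bounded. On it,
\[
\frac12\int_s^t(\hL+V)\le\int_s^t(\hL+V-m)\le(4\kappa+2C\delta^2)g^2<\frac{c_1}2g^2 .
\]
By Lemma \ref{confine}(b), $d_t<g/10$ for all $t\in\bR$. Thus $x$ is guided on all of $\bR$.

For any two semi-static curves, and any lifts of their phases, \eqref{half} gives $\sup_jb_j\le\frac12\sup_jb_j$. Hence $\zeta=0$. Comparing $x$ with itself, with the lift shifted by $T$, shows that $x$ is periodic. So the Ma\~n\'e set is a single periodic orbit $\Gamma$.

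Suppose that the derivative of the Poincar\'e map of $\Gamma$, on its energy level, has an eigenvalue of modulus one. Then some vector $e\ne0$ has a bounded orbit under this derivative. Take a curve of initial conditions on the section, parametrized by $\theta$, that starts at $\Gamma$ with derivative $e$. On each bounded range of phases the corresponding extremals are guided for small $\theta$. Compare them with $\Gamma$.

The flow is $C^1$, and each level set of the phase lies in a transversal hyperplane. So $\zeta/\theta$ converges locally uniformly as $\theta\to0$. The limit is bounded on $\bR$ and satisfies \eqref{half} for every $j$. It therefore vanishes, which contradicts $e\ne0$.
\end{proof}

\section{The proof of Theorem A}
We now drop the assumption $L(x,0)>0$.

\begin{proof}[The proof of Theorem A]
\emph{Openness.} Let $V\in\cU$, let $\Gamma$ be the corresponding orbit, and let $V_n\to V$ in $C^2$. The critical values converge. So semi-static curves of $L+V_n$ have bounded energy, and their limits are semi-static for $L+V$. Hence the Ma\~n\'e sets of $L+V_n$ eventually lie in any given neighborhood of $\Gamma$.

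The Hamiltonian vector fields converge locally in $C^1$. By hyperbolicity there is a neighborhood of $\Gamma$ which, for large $n$, contains at most one complete orbit of energy $c(L+V_n)$. This orbit is the hyperbolic continuation of $\Gamma$. Since the Ma\~n\'e set is nonempty, $V_n\in\cU$.

\emph{Density.} For $j\ge1$ let
\[
\cR_j=\{V\in C^2(M):\ a_{L+V}(T)<T^{-j}\text{ for some }T\ge j\}.
\]
This set is open. It contains every $V$ for which some closed curve, possibly constant, has zero action, since that curve can be iterated. For any other $V$, Proposition \ref{first} applies to $L+V+c(L+V)$. So $\cR_j$ is dense, and by Baire's theorem $\bigcap_j\cR_j$ is dense.

We may therefore assume that $0\in\bigcap_j\cR_j$ and $c(L)=0$. Given $\eps$, we must find $V\in\cU$ with $\|V\|_{C^2}\le C\eps$. There are three cases.

Case 1: $L(x,0)>0$ for all $x$, and $a(T)>0$ for all $T$. Take $\kappa$ from Proposition \ref{second}, and choose $j$ with $(2^j-\frac32)\kappa\ge C_1$. Let $T$ minimize $T^ja(T)$ on $[\tau,T_0]$, and let $\gamma$ realize $A=a(T)$. Since $0\in\cR_i$ for all $i>j$, we have $A\to0$ as $T_0\to\infty$. By Lemma \ref{gap}, the number $g=\sqrt{A/\kappa}$ is at most $\gap(\gamma)$. Proposition \ref{second} applies.

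Case 2: $L(x,0)>0$ for all $x$, and $a(T)=0$ for some $T$. By \eqref{lower}, a closed extremal of zero action is a nonconstant periodic orbit of the Lipschitz field $X$. With its least period it is a simple curve, hence a loop with $A=0$ and positive gap. Proposition \ref{second} applies with any small $g$.

Case 3: $L(x_0,0)=0$ for some $x_0$. Put $V=\eps|x-x_0|^2$, so that $c(L+V)=0$. Let $x$ be semi-static for $L+V$. The integral of $\hL+V$ along its segments is bounded. So $x$ comes arbitrarily close to $x_0$ at arbitrarily large positive and negative times. Comparing with short geodesics between such times gives $\int_\bR V(x)=0$, that is, $x\equiv x_0$.

Suppose this fixed point has a purely imaginary eigenvalue. In a chart, the linearized equation then has a nonzero periodic solution $w$, possibly constant. Let $B$ be the Hessian of $L+V$ at $(x_0,0)$. As in \eqref{identity}, with $Z=(\chi w,(\chi w)^{\textstyle\cdot})$,
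\[
\int B[Z,Z]\le C\int\dot\chi^2|w|^2 .
\]
The contribution of $L$ to the left side is nonnegative, because the constant curve minimizes. Hence $c\eps\int\chi^2|w|^2\le C\int\dot\chi^2|w|^2$. This is false for slowly varying $\chi$, so the fixed point is hyperbolic.
\end{proof}

\begin{proof}[The proof of Corollary \ref{cor}]
Represent $H^1(M,\bR)$ by a linear space of smooth closed forms. Each $L-\omega$ is Tonelli, and the openness argument above applies when $V$ and $\omega$ vary together. Intersect the sets $\cU$ of the Lagrangians $L-\omega$, with $\omega$ ranging over a countable dense set.
\end{proof}

\section{Zero-temperature measures for continuous alphabets}
We prove Theorem B by establishing discrete versions of the preceding lemmas.

\subsection{Paths and semi-static points}
Embed $S$ in $\bR^D$, with retraction $\pi$. Let $\beta$ be the largest integral of $\phi$ over invariant measures, and put $h=\beta-\phi$.

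For $x\in S^\bZ$ we call $x[i]=(x_i,\dots,x_{i+k-2})$ a \emph{window}, and we write $\bar x_i=(x_i,\dots,x_{i+k-1})$. The \emph{path} of $x$ from $x[s]$ to $x[t]$ has length $t-s$ and action $\sum_{s\le i<t}h(\bar x_i)$. Paths with a common end window can be concatenated. Closed paths correspond to periodic points and have nonnegative action. Let $a(T)$ be the least action of a closed path of length $T$.

Let $u(p)$ be the infimum of the actions of paths of length at least $k$ that end at $p$. It is finite, because every path can be closed at bounded cost, and it is continuous. Moreover,
\[
\widehat h(\bar x_i)=h(\bar x_i)+u(x[i])-u(x[i+1])\ge0 .
\]
A point is \emph{semi-static} if each of its paths has least action among all paths with the same end windows. The function $\widehat h$ vanishes on the support of every maximizing measure, so these supports consist of semi-static points. The set of semi-static points is compact and depends upper semicontinuously on $\phi$.

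Semi-static points, and periodic points realizing $a(T)$, are critical for the action at each coordinate. Hence:
\begin{equation}\label{critical}
\text{moving one of their windows by $\rho$ changes the action by $O(\rho^2)$.}
\end{equation}
The constant depends only on $S$, $k$ and a bound for the $C^2$ norm of the potential.

\emph{Closing.} If $x$ is semi-static and $t-s\ge k$, then
\begin{equation}\label{dclosing}
a(t-s)\le C|x[s]-x[t]|^2 .
\end{equation}
Indeed, move $x[t]$ to $x[s]$, and cut out the resulting closed path from a long path of $x$. What remains has at least the original action, so \eqref{dclosing} follows from \eqref{critical}.

\emph{Gaps.} The gap of a $T$-periodic point $\gamma$ is the least distance between two of its $T$ windows (it is $1$ if $T=1$). Suppose that $a>0$, that $T$ minimizes $T^ja(T)$ on $\{1,\dots,T_0\}$, and that $\gamma$ realizes $A=a(T)$. If $A$ is small in terms of $j$, then
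\begin{equation}\label{dgap}
A\le C\gap(\gamma)^2\quad(j=0),\qquad(2^j-1)A\le C\gap(\gamma)^2\quad(j\ge1).
\end{equation}
To see this, let $p\le T/2$ be the cyclic distance between the positions of two windows realizing the gap.

If $p<k$, the gap is bounded below for small $A$. Otherwise a limit would be a closed path of length $p$ with $\widehat h=0$, contrary to $a>0$.

If $p\ge k$, move one window to the other. By \eqref{critical}, $\gamma$ splits into two closed paths of total action at most $A+C\gap(\gamma)^2$. Conclude as in Lemma \ref{gap}.

\subsection{The channel}
Let $\gamma$ realize $A=a(T)$, with $g\le\gap(\gamma)$ and $A\le Kg^2$. Let $d$ be the distance to the set $\{\bar\gamma_i\}$, and define $V$ on $S^k$ by \eqref{channel}. We study $h+V$, that is, the potential $\phi-V$. Its least mean value $m$ lies in $[0,A/T]$.

Write $d_i=d(\bar x_i)$. If $d_i<g/10$, then $\bar x_i$ has a well defined phase in $\bZ/T\bZ$. If also $d_{i+1}<g/10$, the phase advances by one, because $\bar x_i$ and $\bar x_{i+1}$ share a window.

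\begin{lemma}\label{dconfine}
If $x$ is semi-static for $h+V-m$ and $s<t$, then
\[
\sum_{s\le i<t}V(\bar x_i)\le m(t-s)+C(A+d_s^2+d_t^2).
\]
\end{lemma}
\begin{proof}
Follow $\gamma$ from the window nearest to $x[s]$ to the window nearest to $x[t]$, and then back. Use paths $z$ and $z'$ of lengths between $k$ and $k+T$. Together they cover $\gamma$ at most $2k+2$ times.

Move the two junction windows to $x[s]$ and $x[t]$. We write $h(z)$ and $V(z)$ for sums along a path. By \eqref{critical},
\[
h(z)+h(z')+V(z)\le C(A+d_s^2+d_t^2).
\]
Let $y$ be the path of $x$ from $x[s]$ to $x[t]$. Since $x$ is semi-static and $m\ge0$, we have $h(y)+V(y)-m(t-s)\le h(z)+V(z)$. Since $yz'$ is closed, $h(y)+h(z')\ge0$. The lemma follows.
\end{proof}

\begin{lemma}\label{dcontract}
There is $N=N(h,\eps)$ such that the following holds for small $g$. Let $x,y$ be critical for $h+V$, and suppose that $\bar x_i$ and $\bar y_i$ are within $g/10$ of $\bar\gamma_i$ for $|i-j|\le N+2k$. Then $w=y-x$ satisfies
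\[
|w_j|^2\le\tfrac12\max_{|i-j|\le N+k}|w_i|^2 .
\]
This remains true for all potentials sufficiently $C^2$ close to $h+V$.
\end{lemma}
\begin{proof}
Extend the action to sequences near $S$ by composing with $\pi$ and adding $\eps\sum|x_i-\pi(x_i)|^2$. Both $x$ and $y$ remain critical. Let $B$ be the average of the Hessian over the segment from $x$ to $y$. It is a bounded symmetric band matrix, and $(Bw)_i=0$ for $|i-j|\le N$.

Fix $N$. As $A\to0$, limits of segments of $\gamma$ have $\widehat h=0$, so they minimize. As in \eqref{almost}, the contribution of $h$ to $B$ is therefore at least $-o(1)$ on vectors supported in $|i-j|\le N$. The remaining terms contribute at least $2\eps-o(1)$. Hence $B\ge\eps$ on these vectors, also after a small $C^2$ perturbation.

Put $\chi_i=\max(0,1-|i-j|/N)$. Then
\[
\eps|w_j|^2\le\langle B\chi w,\chi w\rangle=-\frac12\sum_{i,l}(\chi_i-\chi_l)^2\langle B_{il}w_l,w_i\rangle\le\frac CN\max_{|i-j|\le N+k}|w_i|^2 .
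\]
Choose $N\ge2C/\eps$.
\end{proof}

\begin{proof}[The proof of Theorem B]
\emph{First perturbation.} Suppose $a>0$. By \eqref{dclosing} and compactness, $\inf a=0$. Let $T$ minimize $a$ on $\{1,\dots,T_0\}$, so that $A\to0$ and $T\to\infty$ as $T_0\to\infty$. By \eqref{dgap} we may take $g=\sqrt{A/K}$ with $K$ fixed.

Wherever $d\ge g/10$ we have $V\ge\eps g^2/100\ge2m$. So by Lemma \ref{dconfine}, a semi-static point of $h+V-m$ has a path of length between $4T$ and $5T$ containing at most $C_*$ such positions. As in Proposition \ref{first}, it traverses some arc of $\gamma$ of length $c_*T$ twice. Lemma \ref{dcontract} and \eqref{dclosing} then give a closed path for $h+V-m$ of length between $c_*T$ and $5T$, and of action at most $C_*e^{-c_*T}$.

The Baire argument of Section 4 now applies. We may assume that for every $j$ there is $T\ge j$ with $a(T)<T^{-j}$.

\emph{Second perturbation.} For any $\kappa>0$ we can find $\gamma$ and arbitrarily small $g\le\gap(\gamma)$ with $A\le\kappa g^2$. If $a>0$, this follows from \eqref{dgap} with $j$ large. Otherwise take a shortest closed path of zero action; its windows are distinct, so its gap is positive.

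Choose $\delta$ small and then $\kappa$ small, in terms of $\eps$. Then $V\ge2m$ where $d\ge\delta g$. By Lemma \ref{dconfine}, a semi-static point has $d_i\le\delta g$ for arbitrarily large positive and negative $i$. If $s<t$ are consecutive such positions, then
\[
\tfrac12\sum_{s<i<t}V(\bar x_i)\le C(\kappa+\delta^2)g^2<\eps g^2/200 .
\]
Hence $d_i<g/10$ for all $i$. By upper semicontinuity the same holds for the semi-static points of all nearby potentials.

For each of these potentials, Lemma \ref{dcontract} shows that two semi-static points with equal phases coincide. So the semi-static points form a single orbit of period $T$, and it carries the only maximizing measure. We have found an open set of such potentials within $C\eps$ of $\phi$.

Finally, every accumulation point of $\mu_{t\phi}$ is maximizing \cite{LMMS}. Uniqueness gives the convergence.
\end{proof}

\appendix
\section{Applications of Theorems A and B}
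\begin{example}
Let $Y$ be a $C^2$ vector field on $M$, and let $L(x,v)=\frac12|v-Y(x)|^2$. Every orbit of $Y$ has zero action and is semi-static. The field may have no periodic orbit and no hyperbolicity, as for an irrational linear flow or a horocycle flow. By Theorem A, an arbitrarily $C^2$ small smooth potential nevertheless reduces the Ma\~n\'e set to one hyperbolic periodic orbit or fixed point.
\end{example}

\begin{example}
Let $S=\bR/\bZ$ and $\phi(x_0,x_1)=\cos2\pi(x_1-x_0-\theta)$, with $\theta$ irrational. The semi-static points are the sequences with $x_{i+1}=x_i+\theta$, and none is periodic. By upper semicontinuity, the periods of the orbits in Theorem B tend to infinity as the potential approaches $\phi$. So the generic periodicity of \cite{WY} extends to continuous alphabets, but the finiteness of their classification does not.
\end{example}

\end{document}
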